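\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\im}{Im}

\title{Optimal regularity conditions in the CLT for Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

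\begin{abstract}
We prove that the linear statistic $\tr\vp(H)$ of a real symmetric Wigner matrix has Gaussian fluctuations for every $\vp$ in the critical Sobolev space $H^{1/2}(\R)$, with variance controlled by $\|\vp\|_{H^{1/2}}^2$. The support of $\vp$ is unrestricted and the entries need not have smooth densities. It is enough that they have all moments, that the off-diagonal law is not singular, and that the diagonal law has infinite support. This is the regularity predicted by Johansson. The best earlier result required $\vp\in H^{1/2+\eps}$, support in the bulk, and smooth densities.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $H$ be an $N\times N$ real symmetric Wigner matrix with eigenvalues $\lambda_1\le\dots\le\lambda_N$, scaled so that their empirical measure approaches the semicircle law on $[-2,2]$. For smooth $\vp$, the centered sum $\tr\vp(H)-\E\tr\vp(H)$ converges, without normalization, to a Gaussian variable \cite{LP,Shc}. The limiting variance is
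\begin{align}\label{eq:V}
V(\vp)&=\frac1{2\pi^2}\int_{-2}^2\int_{-2}^2\frac{(\vp(x)-\vp(y))^2}{(x-y)^2}\frac{4-xy}{\sqrt{4-x^2}\sqrt{4-y^2}}\dd x\dd y+\frac{s_2-2}4c_1^2+\frac{s_4}2c_2^2\notag\\
&=\frac{s_2}4c_1^2+\frac{2+s_4}2c_2^2+\frac12\sum_{k\ge3}kc_k^2,\qquad c_k=\frac2\pi\int_0^\pi\vp(2\cos\theta)\cos k\theta\dd\theta .
\end{align}
Here $s_2$ is the variance of $\sqrt NH_{11}$ and $s_4$ is the fourth cumulant of $\sqrt NH_{12}$. If $s_2>0$ and $s_4>-2$, then $V(\vp)$ is finite exactly when $\vp$ agrees on $[-2,2]$ with an element of $H^{1/2}(\R)$; see Remark \ref{rmk:sharp}.

In his work on invariant ensembles, Johansson \cite{Joh} conjectured that the central limit theorem needs no regularity beyond finiteness of the limiting variance. This has been verified in two determinantal models: by Diaconis and Evans \cite{DE} for the CUE, and by Kopel \cite{Kop} for bounded test functions of the GUE.

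For Wigner matrices the exponent has been lowered in stages. Shcherbina \cite{Shc} treated $H^{3/2+\eps}$. Sosoe and Wong \cite{SW} introduced frequency decompositions into the problem and reached $H^{1+\eps}$ in the Hermitian class. The closest work to ours is that of Landon and Sosoe \cite{LS}, who proved
\begin{equation}\label{eq:LS}
\Var\tr\vp(H)\le C\|\vp\|_{H^{1/2+\eps}}^2
\end{equation}
for $\vp$ supported in a fixed compact subset of $(-2,2)$. They assume that the entries are sub-Gaussian, with smooth positive densities whose logarithmic derivatives grow at most polynomially. Zhang \cite{Zha} has recently obtained the $H^{1/2+\eps}$ result for Gaussian $\beta$-ensembles. To our knowledge, the endpoint $H^{1/2}$ was open even for the GOE.

In this paper we remove from \eqref{eq:LS} the $\eps$, the support condition, and the smoothness of the entries.

\subsection{Statement of main results}

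\begin{defn}
A \emph{Wigner matrix} is a real symmetric $N\times N$ matrix $H$ whose entries on and above the diagonal are independent, with $\sqrt NH_{ij}$ of law $\nu$ for $i<j$ and of law $\nu_d$ for $i=j$. Both laws are centered, do not depend on $N$, and have moments of all orders. Their variances are $1$ and $s_2>0$, respectively.
\end{defn}

\begin{defn}
A Wigner matrix is \emph{non-singular} if $\nu$ has a nonzero absolutely continuous part and $\nu_d$ has infinite support.
\end{defn}

An event has \emph{overwhelming probability} if its complement has probability $O(N^{-D})$ for every $D$. Test functions are real valued and Borel.

\begin{thm}\label{thm:main}
Let $H$ be a non-singular Wigner matrix. There are events $\Omega=\Omega_N$ of overwhelming probability and a constant $C$ such that, for all large $N$ and all $\vp\in H^{1/2}(\R)$,
\begin{equation}\label{eq:main1}
\Var\big(\tr\vp(H)\,\big|\,\Omega\big)\le C\|\vp\|_{H^{1/2}}^2 .
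\end{equation}
If $\nu_d$ has a bounded density, then no conditioning is needed:
\begin{equation}\label{eq:main2}
\Var\tr\vp(H)\le C\|\vp\|_{H^{1/2}}^2 .
\end{equation}
\end{thm}

Functions in $H^{1/2}$ may be unbounded, and the only role of $\Omega$ is to guarantee integrability. The bound \eqref{eq:main2} covers the smooth matrices of \cite{LS}, as well as, for example, uniform or centered exponential entries.

\begin{cor}\label{cor:clt}
Let $H$ be non-singular and $\vp\in H^{1/2}(\R)$. Then $\tr\vp(H)-\E[\tr\vp(H)\mid\Omega]$ converges in law to a centered Gaussian of variance $V(\vp)$. If $\vp$ is bounded, or if $\nu_d$ has a bounded density, the centering may be replaced by $\E\tr\vp(H)$.
\end{cor}

Part of the argument also applies to atomic laws.

\begin{thm}\label{thm:atomic}
Suppose only that $\nu$ and $\nu_d$ have infinite support, and let $s>2/3$. For continuous $\vp\in H^s(\R)$ we have $\Var\tr\vp(H)\le C\|\vp\|_{H^s}^2$, and $\tr\vp(H)-\E\tr\vp(H)$ converges in law to a centered Gaussian of variance $V(\vp)$.
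\end{thm}

\begin{rmk}[Sharpness]\label{rmk:sharp}
(a) Since $4-xy\ge\sqrt{4-x^2}\sqrt{4-y^2}$, the form $V$ dominates the squared $H^{1/2}(-2,2)$ seminorm whenever $s_4>-2$. So the norm in Theorem \ref{thm:main} cannot be weakened on $[-2,2]$. In the other direction, Lemma \ref{lem:sob} and the identity $2(4-xy)=(4-x^2)+(4-y^2)+(x-y)^2$ give $V(\vp)\le C\|\vp\|^2_{H^{1/2}}$.

(b) Some regularity across $\pm2$ is necessary. The function $\1_{(2,3)}$ has $V=0$, but the number of eigenvalues in $(2,3)$ has nondegenerate fluctuations.

(c) Some continuity of the entries is necessary. If $\nu$ and $\nu_d$ are purely atomic, then all spectra lie in a fixed countable set. Changing $\vp$ on that set changes $\tr\vp(H)$ at will without changing the class of $\vp$ in $H^{1/2}$.
\end{rmk}

We do not treat finitely supported laws or complex Hermitian matrices. For singular $\nu$, the range $1/2<s\le2/3$ is left open.

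\subsection{Methodology}

At the critical exponent no factor $N^\eps$, or even $\log N$, may be lost at frequencies of order $N$. We therefore do not estimate covariances of resolvents scale by scale, as is done in \cite{LS}. We cut $\vp$ at the frequency $K_0=N^{3/2-\delta}$ and treat everything below $K_0$ at once.

\paragraph{Frequencies below $K_0$.} Changing one entry moves a bulk eigenvalue by about $N^{-3/2}$. So the replacement method of \cite{TV,EYYb}, used with many matching moments, reaches these frequencies with negligible error. It reduces the problem to a matrix with a Gaussian component of order one. For such a matrix we show that moment bounds for \emph{any} function of the spectrum are inherited from the GOE, up to a constant.

For this we couple two Dyson Brownian motions as in \cite{BEYY}. In place of homogenization \cite{Bou} we use an energy argument of Nash type, a tool brought to this equation in \cite{EY}. It shows that after a time of order one the two spectra are at Euclidean distance $O(N^{-1/2})$. The Cameron--Martin formula absorbs a displacement of this size at bounded cost. This last step is a case of Wang's Harnack inequality \cite{Wang}.

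\paragraph{The GOE.} The price is that we need high moments of $H^{1/2}$ statistics of the GOE, edges included. By a theorem of Forrester and Rains \cite{FR}, two superposed GOE spectra split into a GUE spectrum and a second process that interlaces it. The second process is both the spectrum of a bordered GUE matrix and a determinantal process whose kernel is a rank two perturbation of a GUE kernel. We use the first description for the slowly varying part of $\vp$ and the second for the rest.

\paragraph{Frequencies above $K_0$.} As in \cite{LS}, small random shifts of the eigenvalues average out high frequencies. There the shifts come from a Gaussian component, which requires smooth densities. We produce them by re-randomizing a tiny Bernoulli component of a few entries. See \cite{AGKW} for other uses of such Bernoulli decompositions.

\subsection{Organization of paper}

Section \ref{sec:back} collects known results and Section \ref{sec:tech} states the main estimates. These are proved in Sections \ref{sec:sub}, \ref{sec:meso} and \ref{sec:gauss}, and combined in Section \ref{sec:proof}. The appendix contains a weighted Sobolev inequality.

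\section{Background}\label{sec:back}

Throughout, $N$ is large. The constants $C,c>0$ depend only on the entry laws and on fixed parameters, and $A\lesssim B$ means $A\le CB$. We write $X\prec Y$ if, for each $\eps>0$, $|X|\le N^\eps Y$ with overwhelming probability, uniformly in all indices. For a random variable, $\|X\|_q=(\E|X|^q)^{1/q}$. For functions we put
\[
[\vp]_I^2=\iint_{I\times I}\frac{|\vp(x)-\vp(y)|^2}{(x-y)^2}\dd x\dd y,\qquad \|\vp\|_*^2=\|\vp\|_{L^2}^2+[\vp]_\R^2\asymp\int(1+|\xi|)|\hat\vp(\xi)|^2\dd\xi .
\]
Thus $\|\cdot\|_*$ is the $H^{1/2}$ norm. We also set
\[
\kappa(x)=\big||x|-2\big|+N^{-2/3}.
\]
The letter $G$ denotes a GOE matrix, with $\E G_{ij}^2=(1+\delta_{ij})/N$. For a position $e=\{i,j\}$, the matrix $\Delta_e$ has ones at $(i,j)$ and $(j,i)$ and zeros elsewhere.

\subsection{Rigidity and delocalization}

Let $\gamma_\alpha$ be the $\alpha/N$ quantile of the semicircle law. Let $(u_\alpha)$ be an orthonormal eigenbasis of $H$, and let $n_I$ be the number of eigenvalues in $I$.

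\begin{thm}[\cite{EYY,EKYY}]\label{thm:rig}
Let $H$ be symmetric with independent centered entries, of variance $1/N$ off the diagonal and of a common variance $\asymp1/N$ on it. Suppose that all moments of $\sqrt NH_{ij}$ are uniformly bounded. Then
\[
|\lambda_\alpha-\gamma_\alpha|\prec N^{-2/3}\min(\alpha,N+1-\alpha)^{-1/3},\qquad |u_\alpha(i)|^2\prec N^{-1},\qquad (n_I-N|I|/\pi)_+\prec1,
\]
simultaneously for all $\alpha$, $i$ and all intervals $I$.
\end{thm}

The cited papers normalize the row sums of the variances to be $1$, which is arranged by multiplying $H$ by $1+O(1/N)$. In particular $\|H\|\le3$ with overwhelming probability, and $\|\sum_\alpha(\lambda_\alpha-\gamma_\alpha)^2\|_q=O(N^{-1+\eps})$ for each fixed $q$ and $\eps$.

\subsection{Wegner-type estimates}

\begin{thm}\label{thm:weg}
Let $f\ge0$.

\textup{(a) (\cite{Weg})} If $\nu_d$ has a bounded density, then $\E\tr f(H)\le CN^{3/2}\int f$.

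\textup{(b) (\cite[Theorem 1]{APSSS})} For any symmetric $A$ and $t>0$, $\E\tr f(A+\sqrt t\,G)\le Ct^{-1/2}N\int f$.
\end{thm}

\subsection{Sobolev inequalities}

\begin{lem}\label{lem:sob}
For $p\ge2$ and any bounded interval $I$,
\begin{gather}
\|\vp\|_{L^p}\le C\sqrt p\,\|\vp\|_*,\qquad \Big(\frac1{|I|}\int_I|\vp|^p\Big)^{1/p}\le C\sqrt p\,\Big(\frac1{|I|}\int_I\vp^2+[\vp]_I^2\Big)^{1/2},\label{eq:sob1}\\
\iint\frac{|\vp(x)-\vp(y)|^p}{(x-y)^2}\,\frac{\kappa(x)+\kappa(y)}{\sqrt{\kappa(x)\kappa(y)}}\dd x\dd y\le\big(C\sqrt p\,\|\vp\|_*\big)^p.\label{eq:sob2}
\end{gather}
The constant is absolute, and \eqref{eq:sob2} also holds with $\kappa(x)=||x|-2|$.
\end{lem}

The proof is in Appendix \ref{app}.

\section{Main technical estimates}\label{sec:tech}

Fix $0<\delta\le1/100$ and put $K_0=N^{3/2-\delta}$. The first two results are proved in Sections \ref{sec:gauss} and \ref{sec:dom}, respectively.

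\begin{thm}\label{thm:goe}
For $\vp\in C_c^\infty(-4,4)$ and all $q\ge2$,
\[
\|\tr\vp(G)-\E\tr\vp(G)\|_q\le Cq^{3/2}\|\vp\|_*.
\]
\end{thm}

\begin{thm}\label{thm:dom}
Let $W$ be a Wigner matrix whose two entry laws have finite support, independent of $G$, and let
\begin{equation}\label{eq:Ht}
H_t=e^{-t/2}W+\sqrt{1-e^{-t}}\,G.
\end{equation}
Fix $T>0$. If $F$ is a Borel function of the spectrum with $\|F(G)\|_q\le q^{3/2}$ for all $q\ge2$, then $\E F(H_{3T})^2\le C$. The constant depends only on $T$ and the laws of the entries of $W$.
\end{thm}

The next result is proved in Section \ref{sec:comp}.

\begin{thm}\label{thm:meso}
Let $\nu$ and $\nu_d$ have infinite support. If $\hat\vp$ is supported in $[-K_0,K_0]$, then $\Var\tr\vp(H)\le C\|\vp\|_*^2$. Moreover, $\E n_I\le CN^{-1/2+\delta}$ for every interval with $|I|\le1/K_0$.
\end{thm}

We record a consequence. Let $K\ge K_0$, let $\hat\vp$ be supported in $[-2K,2K]$, and define
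\[
\Phi(x)=\sup_{|s|\le1/K}\big(|\vp(x+s)|+K^{-1}|\vp'(x+s)|\big).
\]
Tile $\R$ by intervals $I$ of length $1/K$. The bound $\sup_I|f|^2\le2K\int_I|f|^2+2K^{-1}\int_I|f'|^2$ and Plancherel's theorem give $\sum_I\sup_I\Phi^2\lesssim K\|\vp\|_{L^2}^2$. Hence
\begin{equation}\label{eq:env}
\E\sum_\alpha\Phi(\lambda_\alpha)^2\lesssim N^{-1/2+\delta}K\|\vp\|_{L^2}^2 .
\end{equation}

The last two results are proved in Section \ref{sec:sub}.

\begin{thm}\label{thm:sub}
Let $H$ be non-singular, $\delta=1/100$ and $K\ge K_0$. If $\hat\vp$ is supported in $\{K\le|\xi|\le2K\}$, then $\E(\tr\vp(H))^2\le CN^{-1/4}\|\vp\|_*^2$.
\end{thm}

\begin{thm}\label{thm:uv}
Let $H$ be non-singular. There is an event $\Omega$ of overwhelming probability, determined by $H$, such that $\E[\1_\Omega\tr f(H)]\le CN^{7/2}\int f$ for all Borel $f\ge0$.
\end{thm}

\section{Sub-microscopic frequencies}\label{sec:sub}

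In this section $H$ is non-singular and $e$ ranges over off-diagonal positions. Write $h_e=\sqrt NH_e$. Fix $b>0$ and a bounded Borel set $B$ of positive measure such that the restriction of $\nu$ to $B$ has a density between $b$ and $1/b$.

For a set $J$ of eigenvalue indices, let $\mathcal X_J$ be the space of symmetric matrices with range in the span of $\{u_\alpha\}_{\alpha\in J}$. Delocalization gives
\begin{equation}\label{eq:Xij}
|X_{ij}|\prec|J|N^{-1}\|X\|_\HS,\qquad X\in\mathcal X_J .
\end{equation}

\subsection{Two lemmas}

\begin{lem}\label{lem:spread}
Let $(a_e)$ be i.i.d.\ Bernoulli variables of mean $p\ge p_0>0$, with arbitrary dependence on $H$. With overwhelming probability,
\[
\sum_ea_eX_e^2\ge\tfrac13p_0\|X\|_\HS^2\qquad\text{for all }|J|\le N^{1/100}\text{ and }X\in\mathcal X_J.
\]
\end{lem}

\begin{proof}
Let $\|X\|_\HS=1$, and let $A$ be the symmetric matrix with entries $a_e$ and zero diagonal. The standard norm bound for matrices with independent bounded entries gives $\|A-p\1\1^T\|\prec N^{1/2}$. The matrix $(X_{ij}^2)$ has rank at most $|J|^2$, so by \eqref{eq:Xij} its trace norm is $\prec|J|^3/N$. Therefore $|2\sum_ea_eX_e^2-p|\prec|J|^3N^{-1/2}$.
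\end{proof}

\begin{lem}\label{lem:avg}
Let $S$ be a finite set, $0<\theta\le1$ and $|S|\theta^4\le1$. Let $f:\R^S\to\mathbb C$ satisfy $|\partial^{\mathbf k}f|\le A\theta^{|\mathbf k|}$ for all multi-indices $\mathbf k$. Suppose that $f(y+sv)=e^{\ii\tau s}f(y)$ for some $v\ne0$, some $\tau\in\R$, and all $y,s$. If $y$ is uniform on $\{\pm1\}^S$, then
\[
|\E f(y)|\le CA\exp\big(-\tau^2/2|v|^2\big).
\]
\end{lem}

\begin{proof}
Consider the Banach space with norm $\sup_{\mathbf k}\theta^{-|\mathbf k|}\|\partial^{\mathbf k}f\|_\infty$. On it, $\partial_e$ has norm at most $\theta$, and $e^{s\partial_e}$ is translation in the coordinate $e$. Averaging over a sign is therefore $\cosh\partial_e$, and averaging over a standard Gaussian is $e^{\partial_e^2/2}$.

Since $e^{-z^2/2}\cosh z=1+O(z^4)$, the operator $\prod_ee^{-\partial_e^2/2}\cosh\partial_e$ has norm at most $(1+C\theta^4)^{|S|}\le C$. Let $\tilde f$ be the image of $f$ under it. Then $|\tilde f|\le CA$, and $\E f(y)=\E\tilde f(g)$ for a standard Gaussian vector $g$. The operator commutes with translations, so $\tilde f(y+sv)=e^{\ii\tau s}\tilde f(y)$. Integrating out the component of $g$ along $v$ proves the claim.
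\end{proof}

\subsection{Proof of Theorem \ref{thm:sub}}

Let $\|\vp\|_*=1$, so that $K\|\vp\|_{L^2}^2\lesssim1$ and $\|\vp\|_{L^\infty}\lesssim\|\hat\vp\|_{L^1}\lesssim1$. Set
\[
\sigma=N^{3/2-2\delta}/K\le N^{-\delta}.
\]

\emph{Step 1: resampling.} By continuity of translation in $L^1$, the measure $b\1_B(x-\sigma)\1_B(x+\sigma)\dd x$ has mass $p\ge b|B|/2$. Its translates by $\pm\sigma$ are both dominated by $\nu$. We can therefore write
\[
h_e=m_e+\sigma a_ey_e ,
\]
where the pairs $(m_e,a_e)$ are i.i.d., $a_e$ is Bernoulli of mean $p$, and the $y_e$ are uniform signs independent of these pairs.

Form a set $S$ by keeping each $e$ with $a_e=1$ independently with probability $\varpi=N^{6\delta-2}$. Let $\tilde y_e$, $e\in S$, be fresh uniform signs. Then
\[
\tilde H=H+M,\qquad M=\sigma N^{-1/2}\sum_{e\in S}(\tilde y_e-y_e)\Delta_e ,
\]
has the same law as $H$. In Steps 2 and 3 we work on an event $\mathcal G$ of overwhelming probability that does not depend on $\tilde y$, and all bounds are uniform in $\tilde y$.

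We have $|S|\le N^{6\delta}$ on $\mathcal G$. In the eigenbasis of $H$, write $\tilde H=\Lambda+M$ with $\Lambda$ diagonal. By delocalization,
\begin{equation}\label{eq:Mab}
|M_{\alpha\beta}|\prec\sigma N^{6\delta-3/2}=N^{4\delta}/K=:\omega,\qquad N\omega\le N^{-1/2+5\delta}.
\end{equation}

\emph{Step 2: reduction to blocks.} Cut the spectrum of $H$ at every gap larger than $1/N$, and call the resulting index sets \emph{clusters}. A cluster $J$ spans an interval of length at most $|J|/N$, so $|J|\prec1$ by Theorem \ref{thm:rig}. Let $B_J=\Lambda_{JJ}+M_{JJ}$, with eigenvalues $b_\alpha$, $\alpha\in J$, in increasing order. We claim that the eigenvalues of $\tilde H$ satisfy
\begin{equation}\label{eq:block}
|\tilde\lambda_\alpha-b_\alpha|\prec N\omega^2\le N^{-1/2+9\delta}/K .
\end{equation}

Let $E$ lie within $1/(2N)$ of the interval spanned by $J$, and put $D=|\Lambda_{J^cJ^c}-E|^{-1/2}$. Theorem \ref{thm:rig} gives $\|D\|_\HS^2\prec N$. Hence $\|DM_{J^cJ^c}D\|\prec N\omega$, which is small. It follows that $\tilde H_{J^cJ^c}-E$ has the same inertia as $\Lambda_{J^cJ^c}-E$, and that
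\[
R(E):=M_{JJ^c}(\tilde H_{J^cJ^c}-E)^{-1}M_{J^cJ}\quad\text{satisfies}\quad\|R(E)\|\le2\|M_{JJ^c}D\|_\HS^2\prec N\omega^2.
\]
Inertia is additive under Schur complements. So the number of eigenvalues of $\tilde H$ below $E$ equals the number of indices preceding $J$, plus the number of negative eigenvalues of $B_J-E-R(E)$. Since $|b_\alpha-\lambda_\alpha|\prec\omega$, we may take $E=b_\alpha\pm N^{1+\eps}\omega^2$. This proves \eqref{eq:block}.

With $\Phi$ as in \eqref{eq:env}, the Cauchy--Schwarz inequality now gives
\begin{equation}\label{eq:diag}
\Big|\tr\vp(\tilde H)-\sum_J\tr\vp(B_J)\Big|^2+\sum_J|\tr\vp(B_J)|^2\prec N^{18\delta}\sum_\alpha\Phi(\tilde\lambda_\alpha)^2 .
\end{equation}

\emph{Step 3: distinct blocks decorrelate.} Let $J\ne J'$ be clusters. The space $\mathcal X=\mathcal X_{J\cup J'}$ has dimension $\prec1$. Condition on $H$ and $(a_e)$, and let $X,X'$ belong to an orthonormal basis of $\mathcal X$. By \eqref{eq:Xij} and Bernstein's inequality,
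\[
\Big|\sum_{e\in S}X_eX_e'-\varpi\sum_ea_eX_eX'_e\Big|\prec N^{3\delta-2}=N^{-3\delta}\varpi .
\]
With Lemma \ref{lem:spread}, this shows that $\sum_{e\in S}X_e^2\ge c\varpi\|X\|_\HS^2$ on $\mathcal X$, for all pairs of clusters.

By duality, the map sending $v\in\R^S$ to the orthogonal projection of $\sum_ev_e\Delta_e$ on $\mathcal X$ has a right inverse of norm $\lesssim\varpi^{-1/2}$. So there is $v\in\R^S$ such that the substitution $\tilde y\mapsto\tilde y+sv$ adds $s$ times the identity to $B_J$, leaves $B_{J'}$ unchanged, and
\[
|v|^2\prec\frac N{\sigma^2\varpi}=N^{-2\delta}K^2 .
\]

For $K\le|\tau|,|\tau'|\le2K$, consider $f(\tilde y)=\tr e^{\ii\tau B_J}\,\tr e^{\ii\tau'B_{J'}}$ as a function on $\R^S$. It satisfies $f(\tilde y+sv)=e^{\ii\tau s}f(\tilde y)$. The blocks are affine in $\tilde y$, with coefficients of norm $\prec\sigma N^{-3/2}=N^{-2\delta}/K$. By Duhamel's formula, the derivative bounds of Lemma \ref{lem:avg} hold with $A=|J||J'|$ and $\theta=N^{-3\delta/2}$, for which $|S|\theta^4\le1$. Hence $|\E_{\tilde y}f|\le\exp(-N^\delta)$. Integrating against $\hat\vp(\tau)\hat\vp(\tau')$ gives
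\begin{equation}\label{eq:off}
\big|\E_{\tilde y}\big[\tr\vp(B_J)\,\tr\vp(B_{J'})\big]\big|\lesssim\exp(-N^\delta).
\end{equation}

\emph{Step 4: conclusion.} The complement of $\mathcal G$ contributes negligibly, because $|\tr\vp|\lesssim N$. By \eqref{eq:diag}, \eqref{eq:off} and \eqref{eq:env}, for every $\eps>0$,
\[
\E(\tr\vp(H))^2=\E(\tr\vp(\tilde H))^2\lesssim N^{-1/2+19\delta+\eps}.
\]
This is at most $N^{-1/4}$ for small $\eps$. \qed

\subsection{Proof of Theorem \ref{thm:uv}}

Apply Lemma \ref{lem:spread} with $a_e=\1(h_e\in B)$ and $X=u_\alpha u_\alpha^T$. It gives an event $\Omega$ of overwhelming probability on which
\begin{equation}\label{eq:Om}
\sum_{e=\{i,j\}}\1(h_e\in B)\,|u_\alpha(i)u_\alpha(j)|\ge c\qquad\text{for all }\alpha .
\end{equation}

Fix $e$ and all the other entries, and view $\lambda_\alpha$ as a function of $h=h_e$. It is Lipschitz and piecewise analytic, and $\lambda'_\alpha(h)=2N^{-1/2}u_\alpha(i)u_\alpha(j)$ for almost every $h$. The determinant $\det(H-E)$ is a polynomial in $h$ of degree at most two, and it vanishes identically for only finitely many $E$. The area formula therefore gives $\int f(\lambda_\alpha(h))|\lambda_\alpha'(h)|\dd h\le2\int f$. Since $h_e$ has density at most $1/b$ on $B$, \eqref{eq:Om} yields
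\[
\E[\1_\Omega f(\lambda_\alpha)]\lesssim N^{1/2}\sum_e\E\big[\1(h_e\in B)f(\lambda_\alpha)|\lambda_\alpha'(h_e)|\big]\lesssim N^{5/2}\int f .
\]
Summing over $\alpha$ completes the proof. \qed

\section{Micro and mesoscopic frequencies}\label{sec:meso}

\subsection{Proof of Theorem \ref{thm:dom}}\label{sec:dom}

We begin with a crude bound for smooth statistics. Let $f_\tau(x)=(e^{\ii\tau x}-1)/(\ii\tau)$.

\begin{lem}\label{lem:low}
For fixed $q$, all $\tau\in\R$ and all $t\in[T,2T]$,
\[
\|\tr f_\tau(H_t)-\E\tr f_\tau(G)\|_q\le C_q(1+|\tau|)^3.
\]
The same bound holds with $G$ in place of $H_t$.
\end{lem}

\begin{proof}
The convolution of a compactly supported law with a Gaussian satisfies a logarithmic Sobolev inequality \cite{Zim}. This property is stable under scaling and further Gaussian convolution, so it holds for the entries of $\sqrt NH_t$ uniformly in $t\in[T,2T]$. The function $F=\tr f_\tau$ is $O(1)$-Lipschitz in these entries. Hence $\|F-\E F\|_q\le C_q$, both for $H_t$ and for $G$.

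It remains to compare the means. Gaussian integration by parts gives
\[
\frac{\mathrm d}{\mathrm ds}\E F(H_s)=\frac12\sum_e\Big(e^{-s}\,\E G_e^2\;\E\,\partial_e^2F-e^{-s/2}\,\E[W_e\,\partial_eF]\Big),
\]
where $e$ now includes the diagonal. Since $\partial_eF=\tr(e^{\ii\tau H}\Delta_e)$, Duhamel's formula gives $|\partial_e^kF|\le C_k|\tau|^{k-1}$. We apply the cumulant expansion in $W_e$. The second order terms cancel off the diagonal, and we obtain
\[
\Big|\frac{\mathrm d}{\mathrm ds}\E F(H_s)\Big|\lesssim e^{-s}\Big(|\tau|+|\tau|^3+N^{-3/2}\sum_{i<j}\E|\partial_{ij}^3F|\Big).
\]
The derivative $\partial_{ij}^3F$ is an integral, over a set of measure $O(\tau^2)$, of $\tr(U_1\Delta_eU_2\Delta_eU_3\Delta_e)$. Here the $U_l$ are unitary and do not depend on $e$. Each term of this trace is a product of three matrix entries in which the index $i$ occurs three times, so one of the three entries is off-diagonal. Since $\sum_{i,j}|U_{ij}|\le N^{3/2}$ for any unitary $U$, the last term above is $O(\tau^2)$. Integrating over $s\ge t$ proves the lemma.
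\end{proof}

For $t\ge T$, let $\lambda(t)$ and $\mu(t)$ solve
\[
\mathrm d\lambda_\alpha=\sqrt{2/N}\dd B_\alpha+\Big(\frac1N\sum_{\beta\ne\alpha}\frac1{\lambda_\alpha-\lambda_\beta}-\frac{\lambda_\alpha}2\Big)\dd t
\]
with the same Brownian motions, starting from the spectra of $H_T$ and of an independent GOE matrix. The particles do not collide, $\lambda(t)$ is distributed as the spectrum of $H_t$, and $\mu(t)$ as that of $G$ \cite[Section 4.3]{AGZ}. Put
\[
v=\lambda-\mu,\qquad d(t)=N\sum_\alpha v_\alpha(t)^2 .
\]

\begin{prop}\label{prop:nash}
$\E\,d(2T)^{10}\le C$.
\end{prop}

\begin{proof}
The noise cancels in the equation for $v$, and
\begin{equation}\label{eq:diss}
d'(t)=-d(t)-\sum_{\alpha\ne\beta}\frac{(v_\alpha-v_\beta)^2}{(\lambda_\alpha-\lambda_\beta)(\mu_\alpha-\mu_\beta)}\le0 .
\end{equation}
Fix $t\in[T,2T]$ and $1\le L\le N^{1/2}$. With overwhelming probability, all $\lambda_\alpha$ and $\mu_\alpha$ lie within $N^{-1/2}$ of $\gamma_\alpha$. On this event the coefficients in \eqref{eq:diss} are at least $ck_{\alpha\beta}$, where
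\[
k_{\alpha\beta}=L^2\exp\big(-L^2(\gamma_\alpha-\gamma_\beta)^2/2\big).
\]
At least $cNL^{-3/2}$ quantiles lie within $1/L$ of any given one, so $\sum_\beta k_{\alpha\beta}\ge cNL^{1/2}$. Also
\[
\sum_{\alpha,\beta}k_{\alpha\beta}v_\alpha v_\beta=L^2Y,\qquad Y=\int|X(Lg)|^2\frac{e^{-g^2/2}}{\sqrt{2\pi}}\dd g,\qquad X(\tau)=\sum_\alpha e^{\ii\tau\gamma_\alpha}v_\alpha .
\]
Expanding the square in \eqref{eq:diss}, we find that $d'\le-cL^{1/2}d+CL^2Y$ on this event.

By Taylor's formula at $\gamma_\alpha$,
\[
X(\tau)=\sum_\alpha\big(f_\tau(\lambda_\alpha)-f_\tau(\mu_\alpha)\big)+O\Big(|\tau|\sum_\alpha\big[(\lambda_\alpha-\gamma_\alpha)^2+(\mu_\alpha-\gamma_\alpha)^2\big]\Big).
\]
Lemma \ref{lem:low} and rigidity give $\|X(\tau)\|_{20}\lesssim(1+|\tau|)^3$, and so $\|Y\|_{10}\lesssim L^6$.

Let $A(t)=\E\,d(t)^{10}$, an absolutely continuous nonincreasing function. By rigidity $A\le N^{10}$, and the exceptional event contributes at most $1$ to $A$. Using $d'\le0$ on that event, and H\"older's inequality, we get
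\[
A'\le-cL^{1/2}(A-1)+CL^8A^{9/10}.
\]
As long as $A$ exceeds a large constant, we may choose $L=c'A^{1/75}$ with $c'$ small. This gives $A'\le-c''A^{1+1/150}$. Hence $A(2T)$ is bounded by a constant that does not depend on $A(T)$.
\end{proof}

We can now prove Theorem \ref{thm:dom}. For a function $\Psi\ge0$ of the spectrum, let
\[
P\Psi(\lambda)=\E\,\Psi\big(e^{-T/2}\operatorname{diag}(\lambda)+\sqrt{1-e^{-T}}\,G\big).
\]
Write $\lambda,\mu,d$ for the values at time $2T$. By orthogonal invariance, $\E\Psi(H_{3T})=\E P\Psi(\lambda)$ and $\E\Psi(G)=\E P\Psi(\mu)$.

The Gaussian measures defining $P\Psi(\lambda)$ and $P\Psi(\mu)$ have the same covariance. The squared Cameron--Martin distance between their means is $d/(2e^T-2)$. H\"older's inequality therefore gives, for every $p>1$,
\[
P\Psi(\lambda)\le\big(P\Psi^p(\mu)\big)^{1/p}\exp\big(Cd/(p-1)\big).
\]
Take $\Psi=F^2$ and $p=2+\lfloor d\rfloor$, so that the exponential is bounded. By H\"older's inequality again and Proposition \ref{prop:nash},
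\[
\E F(H_{3T})^2\lesssim\sum_{p\ge2}\PP(d\ge p-2)^{1-1/p}\,\|F(G)\|_{2p}^2\lesssim\sum_{p\ge2}p^{-5}p^3<\infty .\tag*{\qed}
\]

\subsection{Proof of Theorem \ref{thm:meso}}\label{sec:comp}

Let $\ell=\lceil40/\delta\rceil$. We first choose $T>0$ and a finitely supported $W$ such that the entries of $H'=H_{3T}$, defined by \eqref{eq:Ht}, match those of $H$ up to the $\ell$th moment.

Matching up to order $2\ell$ is a triangular linear system for the moments $m_k$ of an entry of $\sqrt NW$. Its solution is continuous in $T$. At $T=0$ the Hankel matrix $(m_{i+j})_{0\le i,j\le\ell}$ is positive definite, because $\nu$ and $\nu_d$ have infinite support. It remains so for small $T$. Gaussian quadrature then provides a finitely supported law with moments $m_0,\dots,m_{2\ell-1}$, as required.

\begin{prop}\label{prop:comp}
If $\hat\vp$ is supported in $[-K_0,K_0]$ and $\|\vp\|_{L^2}\le1$, then
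\[
\big|\E(\tr\vp(H))^r-\E(\tr\vp(H'))^r\big|\lesssim N^{-10},\qquad r=1,2.
\]
\end{prop}

\begin{proof}
The function $\vp$ is entire. With $\eta=1/K_0$ we have $\|\vp(\cdot\pm\ii\eta)\|_{L^2}\le3$, and $|\tr\vp|\le N^2$. For a symmetric matrix $A$ with resolvent $R(z)=(A-z)^{-1}$, Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
\tr\vp(A)=\frac1{2\pi\ii}\sum_\pm\pm\int\vp(x\pm\ii\eta)\tr R(x\pm\ii\eta)\dd x .
\end{equation}

Replace the entries of $H$ by those of $H'$ one at a time. Let $A$ be one of the intermediate matrices, let $e$ be the next position, and put $A^0=A-A_e\Delta_e$. By Theorem \ref{thm:rig}, uniformly in $x$,
\[
|R_{ij}(x\pm\ii\eta)|\prec\frac1N\sum_\alpha\frac1{|\lambda_\alpha-x\mp\ii\eta|}\prec N^{1/2-\delta}.
\]
Adding $\zeta\Delta_e$ to $A$ changes $\tr R$ by $\sum_{k\ge1}(-\zeta)^k\tr\big((R\Delta_e)^kR\big)$. The $k$th term is at most $(2|\zeta|)^k\|R\|^2\max_{i,j}|R_{ij}|^{k-1}$. With $\rho=N^{-1/2+\delta/2}$, the series therefore converges geometrically for $|\zeta|\le2\rho$. Moreover, $x\mapsto\|R(x\pm\ii\eta)\|^2$ has $L^2$ norm $O(N^3)$, and $|A_e|\prec N^{-1/2}$.

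By \eqref{eq:cauchy}, the following event thus has overwhelming probability: the function $F(\zeta)=\tr\vp(A^0+\zeta\Delta_e)$ extends analytically to $|\zeta|<\rho$ and is bounded there by $CN^3$. This event depends only on $A^0$. On it, $F(h)^r$ differs from its Taylor polynomial of degree $\ell$ by $O(N^6(|h|/\rho)^{\ell+1})$ for every real $h$. For $|h|>\rho/2$ this uses the trivial bound $|F(h)|\le N^2$.

The Taylor polynomial has the same expectation for the old and the new entry. So each replacement costs $O(N^{6-\delta\ell/2})=O(N^{-14})$, and there are at most $N^2$ replacements.
\end{proof}

Now let $\|\vp\|_*=1$. Choose $\chi\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$. Then $\|\chi\vp\|_*\lesssim1$, so Theorems \ref{thm:goe} and \ref{thm:dom} give $\Var\tr(\chi\vp)(H')\le C$. The cutoff can be dropped, since $\|H'\|\le3$ with overwhelming probability and $|\tr\vp|\le N^2$. Proposition \ref{prop:comp} transfers the bound to $H$.

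For the second assertion, let $E\in I$ and take
\[
\vp(x)=\Big(\frac{\sin(K_0(x-E)/2)}{K_0(x-E)/2}\Big)^2 .
\]
Then $\vp\ge\frac12\1_I$ and $\int\vp=2\pi/K_0$. Proposition \ref{prop:comp} and Theorem \ref{thm:weg}(b) give $\E n_I\lesssim N/K_0$. \qed

\section{Estimates for the Gaussian ensembles}\label{sec:gauss}

This section proves Theorem \ref{thm:goe}. It does not use Sections \ref{sec:sub} and \ref{sec:meso}.

Let $\psi_k$ be the orthonormal Hermite functions in $L^2(\R)$, scaled so that $\psi_k$ is a polynomial of degree $k$ times $e^{-Nx^2/4}$. Let $\Pi_n$ be the orthogonal projection on the span of $\psi_0,\dots,\psi_{n-1}$. We use the classical identities \cite[Section 3.2]{AGZ}
\begin{gather}
\psi_k'=\tfrac{\sqrt N}2\big(\sqrt k\,\psi_{k-1}-\sqrt{k+1}\,\psi_{k+1}\big),\qquad\psi_k''=-N^2P_k\psi_k,\quad P_k(x)=\frac{k+1/2}N-\frac{x^2}4,\label{eq:herm}\\
\Pi_n(x,y)=\frac{\psi_n(x)\psi_n'(y)-\psi_n'(x)\psi_n(y)}{N(x-y)}-\frac12\psi_n(x)\psi_n(y).\label{eq:CD}
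\end{gather}
For $|k-N|\le2$ we have
\begin{equation}\label{eq:PR}
|\psi_k(x)|+\frac{|\psi_k'(x)|}{N\kappa(x)^{1/2}}\lesssim\kappa(x)^{-1/4}\exp\big(-cN\kappa(x)^{3/2}\1_{|x|\ge2}\big).
\end{equation}
The bound on $\psi_k$ follows from the Plancherel--Rotach asymptotics \cite{DKMVZ}. The bound on $\psi_k'$ follows by interpolating between $\psi_k$ and $\psi_k''$ on an interval of length $cN^{-1}\kappa^{-1/2}$.

\subsection{The GUE}

The $n$-point ensemble with density proportional to $\prod_{i<j}(y_i-y_j)^2e^{-N\sum y_j^2/2}$ satisfies
\[
\E e^{\sum f(y_j)}=D_n(f):=\det(\Pi_ne^f\Pi_n),\qquad\E\sum f(y_j)=\tr(f\Pi_n),
\]
where the determinant is taken on the range of $\Pi_n$.

\begin{prop}\label{prop:gue}
Let $n\in\{N-1,N\}$, and let $f$ be real and bounded with $\|f\|_*\le A$. Then $\log D_n(f)\le\tr(f\Pi_n)+C_A$. Consequently,
\begin{equation}\label{eq:guemom}
\Big\|\sum f(y_j)-\E\sum f(y_j)\Big\|_q\le Cq\|f\|_*,\qquad q\ge1 .
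\end{equation}
\end{prop}

\begin{proof}
Write $\Pi=\Pi_n$ and $\tilde\Pi=e^f\Pi e^{-f}$. Both are idempotent, so $\Pi\tilde\Pi\Pi=\Pi-\Pi(\Pi-\tilde\Pi)^2\Pi$. Hence
\[
D_n(f)D_n(-f)=\det(\Pi\tilde\Pi\Pi)\le\exp\|\Pi-\tilde\Pi\|_\HS^2=\exp\iint\Pi(x,y)^2\big(e^{f(x)-f(y)}-1\big)^2\dd x\dd y .
\]
By \eqref{eq:CD} and \eqref{eq:PR},
\[
\Pi(x,y)^2\lesssim\frac{\kappa(x)+\kappa(y)}{\sqrt{\kappa(x)\kappa(y)}\,(x-y)^2}+\psi_n(x)^2\psi_n(y)^2,\qquad\|\psi_n^2\|_{L^{3/2}}\lesssim1 .
\]
Lemma \ref{lem:sob} and H\"older's inequality give $\iint\Pi(x,y)^2|f(x)-f(y)|^p\le(CA\sqrt p)^p$ for $p\ge2$. Since $(e^u-1)^2\le\sum_{p\ge2}|2u|^p/p!$, we obtain $D_n(f)D_n(-f)\le e^{C_A}$. Finally, $\log D_n(-f)\ge-\tr(f\Pi)$ by Jensen's inequality. Applying the result to $\pm f/\|f\|_*$ gives \eqref{eq:guemom}.
\end{proof}

\subsection{Superposition of two GOE spectra}

Let $G'$ be an independent GOE matrix of size $N+1$, whose entries also have variances $(1+\delta_{ij})/N$. Merge the spectra of $G$ and $G'$, and label the points
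\[
x_0<y_1<x_1<\dots<y_N<x_N.
\]
Let $\mathcal V$ denote the Vandermonde determinant. By \cite[Lemma 4.1 and (4.6)]{FR}, the joint density on the interlacing set is proportional to
\begin{equation}\label{eq:FR}
\mathcal V(x)\mathcal V(y)\exp\Big(-\frac N4\sum x_i^2-\frac N4\sum y_j^2\Big).
\end{equation}
We use two descriptions of this law.

\paragraph{A bordered matrix.} Let $y$ be the $N$-point ensemble of the previous subsection. Independently, let $r_0$ be a centered Gaussian of variance $2/N$, and let $r_1,\dots,r_N$ be independent exponentials of mean $2/N$. Define $x$ by
\begin{equation}\label{eq:Q}
Q(z):=z-r_0+\sum_{j=1}^N\frac{r_j}{y_j-z}=\frac{\prod_i(z-x_i)}{\prod_j(z-y_j)} .
\end{equation}
The map $r\mapsto x$ is a bijection onto the configurations that interlace $y$. The Cauchy determinant formula gives $\mathrm dr=\mathcal V(x)\mathcal V(y)^{-1}\dd x$, a standard computation (see \cite{FR2}). Also $\sum x_i^2=\sum y_j^2+r_0^2+2\sum_{j\ge1}r_j$. Thus $(x,y)$ has the law \eqref{eq:FR}. In particular, $y$ is a GUE spectrum.

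\paragraph{A determinantal process.} For $k\in\{N-1,N\}$, define $\vartheta_k$ by
\[
\vartheta_k'=\tfrac12\sqrt{Nk}\,\psi_{k-1},\qquad\langle\vartheta_k,\psi_0\rangle=0,
\]
and put $\vartheta_k=\psi_k$ for $k\le N-2$.

\begin{lem}\label{lem:dual}
We have $\langle\vartheta_k,\psi_j\rangle=\delta_{jk}$ for $0\le j,k\le N$. The density of $x$ is proportional to $\det[\psi_j(x_i)]\det[\vartheta_k(x_i)]$. For $k\in\{N-1,N\}$,
\begin{equation}\label{eq:theta}
|\vartheta_k|\lesssim N^{1/2}\ \text{ on }\R,\qquad|\vartheta_k(x)|\lesssim\kappa(x)^{-3/4}\ \text{ for }|x|\le2+N^{-2/3}.
\end{equation}
\end{lem}

\begin{proof}
Let $k\in\{N-1,N\}$ and $a_j=\langle\vartheta_k,\psi_j\rangle$. Integration by parts and \eqref{eq:herm} give
\[
\sqrt{j+1}\,a_{j+1}-\sqrt j\,a_{j-1}=\sqrt k\,\delta_{j,k-1},\qquad j\ge0.
\]
Since $a_0=0$, we get $a_j=\delta_{jk}$ for $j\le k+1$. This proves the first claim.

Next, $\mathcal V(y)e^{-N\sum y_j^2/4}$ is proportional to $\det[\psi_{l-1}(y_j)]$. Integrating each $y_j$ over $(x_{j-1},x_j)$ produces $\det[w_k(x_i)]$, where $(w_k)$ is a basis of the $(N+1)$-dimensional space $\{w:w'\in\operatorname{ran}\Pi_N\}$. The functions $\vartheta_0,\dots,\vartheta_N$ lie in this space by \eqref{eq:herm}, and they are independent. This proves the second claim.

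Finally, write $\psi=\psi_{k-1}$ and $P=P_{k-1}$. For $|x|\le2-N^{-2/3}$ we have $P\asymp\kappa$. Two integrations by parts and \eqref{eq:PR} give
\[
N\int_0^x\psi=-\frac1N\Big(\Big[\frac{\psi'}P-\psi\Big(\frac1P\Big)'\Big]_0^x+\int_0^x\psi\Big(\frac1P\Big)''\Big)=O\big(\kappa^{-3/4}+N^{-1}\kappa^{-9/4}\big)=O(\kappa^{-3/4}).
\]
Also $N\int_{|x|\ge2-N^{-2/3}}|\psi|\lesssim N^{1/2}$. So \eqref{eq:theta} holds for $\vartheta_k-\vartheta_k(0)$. Since $\psi_0$ is a Gaussian of width $N^{-1/2}$ centered at $0$, the condition $\langle\vartheta_k,\psi_0\rangle=0$ then forces $|\vartheta_k(0)|\lesssim1$.
\end{proof}

\subsection{Decomposition of the test function}

Fix $\vp\in C_c^\infty(-4,4)$ with $\|\vp\|_*=1$, and write
\[
\mathcal D(f)=\sum f(x_i)-\sum f(y_j).
\]
We have $\tr\vp(G)+\tr\vp(G')=2\sum\vp(y_j)+\mathcal D(\vp)$. By independence of $G$ and $G'$, Jensen's inequality and \eqref{eq:guemom}, Theorem \ref{thm:goe} follows from
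\begin{equation}\label{eq:goal}
\|\mathcal D(\vp)-\E\mathcal D(\vp)\|_q\le Cq^{3/2}.
\end{equation}

Write $z=E+\ii\eta$. Extend $\vp$ to both half-planes by the Poisson integral. Multiply the extension by a fixed smooth cutoff that is even in $\eta$, equals $1$ on $[-4,4]$, and is supported in $\mathcal R=\{|E|\le5,\ |\eta|\le2\}$. Let $g$ be $\pi^{-1}$ times the $\bar\partial$ derivative of the result. Then $g$ is bounded, $\|g\|_{L^2(\mathbb C)}\lesssim1$, and
\[
\vp(x)=\int_{\mathcal R}\frac{g(z)}{x-z}\dd^2z .
\]
For a large constant $C_0$, let
\[
\mathcal U=\{z\in\mathcal R:|\eta|\ge C_0N^{-1/3}\kappa(E)^{1/2}\}.
\]
Split $\vp=\vp_{\rm lo}+\vp_{\rm hi}$ into the integrals over $\mathcal U$ and over $\mathcal R\setminus\mathcal U$. Both functions are real, bounded and continuous. We prove \eqref{eq:goal} for each of them.

\subsection{The low frequency part}

Let $z\in\mathcal U$ with $\eta>0$; the lower half-plane is symmetric. Put
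\[
s(z)=\frac1N\sum_j\frac1{y_j-z},\qquad w(z)=\E Q(z)=z+2\E s(z).
\]
Since $\|(\cdot-z)^{-k}\|_*\lesssim\eta^{-k}$ for $k=1,2$, the bound \eqref{eq:guemom} gives
\begin{equation}\label{eq:s}
\|s-\E s\|_q+\eta\|s'-\E s'\|_q\lesssim\frac q{N\eta}.
\end{equation}
The GUE satisfies the exact identity $\E[s^2+zs+1]=0$, so $w^2=z^2-4+O((N\eta)^{-2})$. On $\mathcal U$ we have $|z^2-4|\ge c\kappa(E)$ and $(N\eta)^{-2}\le C_0^{-2}\kappa(E)$. For large $C_0$ it follows that
\begin{equation}\label{eq:w}
|w|\ge c\kappa(E)^{1/2},\qquad N\eta|w|\ge c,\qquad|w|\ge\im w=\eta+2\im\E s .
\end{equation}
In particular $\|\im s\|_q\lesssim q|w|$.

We have
\[
Q-w=-r_0+2(s-\E s)+\sum_j\frac{r_j-2/N}{y_j-z}.
\]
Conditionally on $y$, the $L^q$ norm of the last sum is $\lesssim q(\im s/N\eta)^{1/2}$. Its derivative in $z$ obeys the same bound with an extra factor $1/\eta$. With \eqref{eq:s} and \eqref{eq:w} we obtain
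\[
\|Q-w\|_q+\eta\|Q'-w'\|_q\lesssim q^{3/2}\Big(\frac{|w|}{N\eta}\Big)^{1/2}.
\]
From \eqref{eq:Q} we have $|Q'|\le\im Q/\eta$, and so $|Q'/Q|\le1/\eta$. Therefore
\[
\Big\|\frac{Q'}Q-\frac{w'}w\Big\|_q=\Big\|\frac{Q'-w'}w-\frac{Q'}Q\,\frac{Q-w}w\Big\|_q\lesssim\frac{q^{3/2}}{(N\eta^3\kappa(E)^{1/2})^{1/2}} .
\]
Again by \eqref{eq:Q}, $\mathcal D(\vp_{\rm lo})=-\int_{\mathcal U}g\,Q'/Q\dd^2z$. The Minkowski and Cauchy--Schwarz inequalities now give \eqref{eq:goal} for $\vp_{\rm lo}$, because
\[
\int_{\mathcal U}\frac{\mathrm d^2z}{N|\eta|^3\kappa(E)^{1/2}}\lesssim N^{-1/3}\int\kappa(E)^{-3/2}\dd E\lesssim1 .
\]

\subsection{The high frequency part}

\begin{lem}\label{lem:hi}
We have $[\vp_{\rm hi}]_\R\lesssim1$, and for $p\ge2$,
\begin{equation}\label{eq:hi}
N^{1/3}\int|\vp_{\rm hi}|^p\kappa^{-1/2}\le(C\sqrt p)^p .
\end{equation}
\end{lem}

\begin{proof}
The Cauchy transform of an $L^2(\mathbb C)$ function has its gradient in $L^2(\mathbb C)$. So the first bound follows from the trace theorem.

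For a test function $f$, let $f^*(E)=\sup_{\eta\ne0}|\int f(x)(x-E-\ii\eta)^{-1}\dd x|$. The weight $\kappa^{1/2}$ is in the Muckenhoupt class $A_2$, uniformly in $N$. The weighted bounds for the maximal function and the Hilbert transform \cite{HMW} give $\int(f^*)^2\kappa^{1/2}\lesssim\int f^2\kappa^{1/2}$. By the definition of $\mathcal U$,
\[
\Big|\int\vp_{\rm hi}f\Big|^2\le\|g\|_{L^2}^2\int_{\mathcal R\setminus\mathcal U}f^*(E)^2\dd^2z\lesssim N^{-1/3}\int f^2\kappa^{1/2}.
\]
By duality, this is \eqref{eq:hi} for $p=2$.

Now tile $\R$ by intervals $I$ on which $\kappa$ is constant up to a bounded factor and $|I|\asymp N^{-1/3}\kappa^{1/2}$. This is possible since $N^{-1/3}\kappa^{1/2}\le\kappa$. The numbers $b_I^2=|I|^{-1}\int_I\vp_{\rm hi}^2+[\vp_{\rm hi}]_I^2$ have a bounded sum. By \eqref{eq:sob1}, the left side of \eqref{eq:hi} is at most $(C\sqrt p)^p\sum_Ib_I^p$, which proves the lemma.
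\end{proof}

Let $\chi$ equal $1$ on $[-2,2]$, vanish for $|x|\ge2+N^{-2/3}$, and be linear in between. Split $\vp_{\rm hi}=f+f_{\rm out}$ with $f=\chi\vp_{\rm hi}$.

\paragraph{Inside the spectrum.} We have $\int(\chi(x)-\chi(y))^2(x-y)^{-2}\dd y\lesssim\kappa(x)^{-1}\le N^{1/3}\kappa(x)^{-1/2}$. So Lemma \ref{lem:hi} gives
\begin{equation}\label{eq:f}
\|f\|_*\lesssim1,\qquad\int(e^{|f|}-1)^2\kappa^{-1/2}\lesssim N^{-1/3}.
\end{equation}
By Lemma \ref{lem:dual} and Andr\'eief's identity,
\[
\E e^{\sum f(x_i)}=\det\big[\langle\vartheta_k,e^f\psi_j\rangle\big]_{0\le j,k\le N}.
\]
The block with $j,k\le N-2$ has determinant $D_{N-1}(f)$. Put $u=e^f-1$, and let $\Pi^f$ be the orthogonal projection on $e^{f/2}\operatorname{ran}\Pi_{N-1}$. By biorthogonality, the Schur complement of this block is the $2\times2$ matrix with entries
\[
\delta_{jk}+\langle\vartheta_k,u\psi_j\rangle-\big\langle e^{-f/2}u\vartheta_k,\ \Pi^fe^{-f/2}u\psi_j\big\rangle,\qquad j,k\in\{N-1,N\}.
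\]
On the support of $f$ we have $|\psi_j|\lesssim\kappa^{-1/4}$ and $|\vartheta_k|\lesssim\kappa^{-3/4}\le N^{1/3}\kappa^{-1/4}$. Both $|u|$ and $|e^{-f/2}u|$ are at most $e^{|f|}-1$. By \eqref{eq:f}, the last term is therefore $O(1)$, and
\[
|\langle\vartheta_k,u\psi_j\rangle|\lesssim\Big(\int u^2\kappa^{-1/2}\Big)^{1/2}\Big(\int\kappa^{-3/2}\Big)^{1/2}\lesssim1 .
\]
So the Schur complement has bounded determinant. The same argument applies to $-f$. Proposition \ref{prop:gue} then gives
\[
\E\exp\Big|\sum f(x_i)-\tr(f\Pi_{N-1})\Big|\le C.
\]
Together with \eqref{eq:guemom}, this proves \eqref{eq:goal} for $f$.

\paragraph{Outside the spectrum.} The one-point functions of $y$ and of $x$ are $\Pi_N(t,t)$ and $\sum_{k\le N}\vartheta_k(t)\psi_k(t)$. By \eqref{eq:herm}--\eqref{eq:PR} and \eqref{eq:theta}, for $|t|\ge2$ both are
\[
\lesssim N^{2/3}e^{-cN\kappa(t)^{3/2}}\lesssim N^{1/3}\kappa(t)^{-1/2}.
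\]
In particular, the number of $y_j$ outside $[-2,2]$ has bounded mean. By Hadamard's inequality, its $k$th factorial moment is at most $C^k$. By interlacing, the total number $n$ of points $x_i,y_j$ outside $[-2,2]$ therefore satisfies $\|n\|_q\lesssim q$. H\"older's inequality and \eqref{eq:hi} give
\[
\|\mathcal D(f_{\rm out})\|_q\le\|n\|_{2q}\Big(\E\sum_i|f_{\rm out}(x_i)|^{2q}+\E\sum_j|f_{\rm out}(y_j)|^{2q}\Big)^{1/2q}\lesssim q^{3/2}.
\]
This completes the proof of \eqref{eq:goal}, and hence of Theorem \ref{thm:goe}. \qed

\section{Proof of main theorems}\label{sec:proof}

Let $\vp_0$ be the Fourier projection of $\vp$ on $|\xi|\le K_0$. For $k\ge1$, let $\vp_k$ be its projection on $K_k<|\xi|\le2K_k$, where $K_k=2^{k-1}K_0$.

\subsection{Proof of Theorem \ref{thm:main}}

Take $\delta=1/100$, let $\|\vp\|_*=1$, and let $\Omega$ be the event of Theorem \ref{thm:uv}. Write
\[
\vp=\vp_0+\sum_{k=1}^{k_1}\vp_k+\vp_\infty,\qquad k_1=\lceil10\log_2N\rceil,
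\]
so that $\|\vp_\infty\|_{L^2}^2\lesssim N^{-10}$. With $m=\E\tr\vp_0(H)$, Theorems \ref{thm:meso}, \ref{thm:sub} and \ref{thm:uv} give
\begin{gather*}
\|\tr\vp_0(H)-m\|_2\lesssim1,\qquad\sum_{k=1}^{k_1}\|\tr\vp_k(H)\|_2\lesssim N^{-1/8}\log N,\\
\E\big[\1_\Omega(\tr\vp_\infty(H))^2\big]\le N\,\E\big[\1_\Omega\tr\vp_\infty^2(H)\big]\lesssim N^{9/2-10}.
\end{gather*}
Hence $\E[\1_\Omega(\tr\vp(H)-m)^2]\le C$, which proves \eqref{eq:main1}.

If $\nu_d$ has a bounded density, then Theorem \ref{thm:weg}(a) and \eqref{eq:sob1} give
\[
\E(\tr\vp(H))^4\le N^3\,\E\tr\vp^4(H)\lesssim N^{9/2}.
\]
Also $|m|\le N^2$. By the Cauchy--Schwarz inequality, $\Omega^c$ contributes $O(N^{-D})$ to $\E(\tr\vp(H)-m)^2$ for every $D$. This proves \eqref{eq:main2}. \qed

\subsection{Proofs of Corollary \ref{cor:clt} and Theorem \ref{thm:atomic}}

For $\vp\in C_c^\infty(\R)$, the central limit theorem with variance \eqref{eq:V} holds for every Wigner matrix \cite[Theorem 1]{Shc}. Such functions are dense in $H^{1/2}(\R)$, and $V$ is continuous on this space by Remark \ref{rmk:sharp}(a). By \eqref{eq:main1}, the error made in approximating $\vp$ is small in probability, uniformly in $N$. This proves the convergence in Corollary \ref{cor:clt}. If $\vp$ is bounded, or if $\nu_d$ has a bounded density, then $\|\tr\vp(H)\|_4\lesssim N^C$, so the two centerings differ by $o(1)$.

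For Theorem \ref{thm:atomic}, choose $\delta$ so small that $\frac12+\delta<(\frac32-\delta)(2s-1)$. This is possible because $s>2/3$. The series $\sum_{k\ge0}\vp_k$ converges uniformly to $\vp$. For $k\ge1$, \eqref{eq:env} gives
\[
\E(\tr\vp_k(H))^2\le N\,\E\tr\vp_k^2(H)\lesssim N^{1/2+\delta}K_k^{1-2s}\|\vp\|_{H^s}^2 .
\]
The square roots of these bounds sum to $o(1)\|\vp\|_{H^s}$. Theorem \ref{thm:meso} handles $\vp_0$, and the variance bound follows. The central limit theorem follows by approximation, as above. \qed

\appendix

\section{Proof of Lemma \ref{lem:sob}}\label{app}

The first inequality in \eqref{eq:sob1} is classical, and follows from the Hausdorff--Young and H\"older inequalities. The second follows from it by rescaling $I$ to unit length and extending by reflection and a cutoff.

For \eqref{eq:sob2}, let $r\ge2$ and $1/\varrho=1/2-1/r$, and put
\[
A_r(h)=|h|^{-1/r}\|\vp(\cdot+h)-\vp\|_{L^r},\qquad\mu(t)=\min(|t|,|t|^{-1/r}).
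\]
The function $\min(1,|t|)(|t|\mu(t))^{-1/2}$ has $L^\varrho$ norm $(2r-2)^{1/\varrho}\lesssim\sqrt r$. The same two inequalities, with the substitution $t=h\xi$, therefore give
\[
A_r(h)^2\lesssim r\int|\hat\vp(\xi)|^2|\xi|\,\mu(h\xi)\dd\xi .
\]
Since $\mu\le1$ and $\int\mu(t)\dd t/|t|=2(1+r)$, for $p\ge2$ we obtain
\begin{equation}\label{eq:besov}
\int A_r(h)^p\frac{\mathrm dh}{|h|}\le2(1+r)\big(C\sqrt r\,\|\vp\|_*\big)^p .
\end{equation}

Put $y=x+h$. As $\kappa$ is $1$-Lipschitz,
\[
\frac{\kappa(x)+\kappa(y)}{\sqrt{\kappa(x)\kappa(y)}}\le3\big(1+k_h(x)+k_h(y)\big),\qquad k_h=(|h|/\kappa)^{1/2}\1_{\kappa\le|h|}.
\]
Moreover $\|k_h\|_{L^{3/2}}\lesssim|h|^{2/3}$, because $\kappa(x)\ge||x|-2|$. By H\"older's inequality in $x$, the left side of \eqref{eq:sob2} is at most
\[
C\int\big(A_p(h)^p+A_{3p}(h)^p\big)\frac{\mathrm dh}{|h|}.
\]
Applying \eqref{eq:besov} with $r=p$ and $r=3p$ finishes the proof. \qed

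\end{document}
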